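# Erdős's jump conjecture fails for 4-graphs, and 1/3 is a non-jump for 3-graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős conjectured that $r!/r^r$, the least positive Turán density of $r$-uniform hypergraphs, is a jump. This was recently disproved for $r\ge5$. We disprove it for $r=4$, so the smallest non-jump for 4-graphs is exactly $3/32$. We also show that $1/3$ is a non-jump for 3-graphs. This improves the previous record $4/9$ of Liu and Mubayi and refutes their conjecture that $4/9$ is the smallest non-jump. Both constructions are explicit, and the proofs are elementary.

## 1. Introduction

Let $\Pi^{(r)}$ be the set of Turán densities
$$\pi(\mathcal F)=\lim_{N\to\infty}\operatorname{ex}(N,\mathcal F)\Big/\binom Nr$$
of possibly infinite families $\mathcal F$ of $r$-graphs. A number $\alpha\in[0,1)$ is a *jump* for $r$-graphs if $\Pi^{(r)}\cap(\alpha,\alpha+c)=\emptyset$ for some $c>0$. Otherwise it is a *non-jump*.

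Erdős [2] proved that every $\alpha<r!/r^r$ is a jump. Frankl and Rödl [4] showed that non-jumps exist for every $r\ge3$. Erdős conjectured that $r!/r^r$ itself is a jump and offered \$500 for a proof or disproof (see [5]).

### Previous results

The following were shown to be non-jumps.

| Non-jump | Range | Source |
|---|---|---|
| $\frac52\cdot r!/r^r$ | $r\ge3$ | Frankl, Peng, Rödl and Talbot [3] |
| $\frac{54}{25}\cdot r!/r^r$ | $r\ge3$ | Yan and Peng [13] |
| $2\cdot r!/r^r$ | $r\ge4$ | Shaw [12] |
| $4/9$ | $r=3$ | Liu and Mubayi [7] |
| $r!/r^r$ | $r\ge5$ | as stated in Gillott and Shaw [5] |

Liu and Pikhurko [8] proved that $\Pi^{(r)}$ contains an interval ending at $1$ for every $r\ge3$. Li, Liu and Mubayi proved that $\Pi^{(r)}=\{0\}\cup[r!/r^r,1]$ for all large $r$, and this has been extended to $r\ge18$. See [6, Section 1] for both statements.

These results leave Erdős's conjecture open for $r=3$ and $r=4$. To my knowledge, the smallest non-jumps previously known in these uniformities are $4/9$ and $3/16$. Liu and Mubayi conjectured that there is no non-jump below $4/9$ for 3-graphs [7, Conjecture 1.2, first part].

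### New results

**Theorem 1.** *The number $4!/4^4=3/32$ is a non-jump for 4-graphs.*

Peng [10] showed that if $c\cdot r!/r^r$ is a non-jump for $r$-graphs, then $c\cdot s!/s^s$ is a non-jump for $s$-graphs for all $s\ge r$. Thus $r!/r^r$ is the smallest non-jump for every $r\ge4$.

The proof also gives Theorem 1 in Erdős's original formulation. For every $c>4^{-4}$ there are $\varepsilon>0$ and arbitrarily large $N$-vertex 4-graphs with at least $(1+\varepsilon)(N/4)^4$ edges in which every set of $m\ge1$ vertices spans fewer than $cm^4$ edges.

**Theorem 2.** *The number $1/3$ is a non-jump for 3-graphs.*

This refutes the conjecture of Liu and Mubayi. We do not decide whether $2/9$ is a jump for 3-graphs, which is now the only open case of Erdős's conjecture.

### Method

Our proof of Theorem 1 loosely resembles the weighted stability approach that Norin and Yepremyan [9] used for Turán numbers of extensions. One works with weighted hypergraphs and uses the degree conditions at an optimal weighting to force any competitor close to the expected extremal blow-up. One then proves an exact local inequality in which every gain is paid for by a loss.

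We study a blow-up that has been modified along a long cycle. The loss is a sum of squares, one for each step of the cycle. When the whole cycle is present, all the squares can vanish at once and a tiny gain survives. Once a vertex of the cycle is deleted, the loss outweighs the gain.

The use of Lagrangians to find non-jumps is due to Frankl and Rödl [4]. As I recall it, the known construction for $r\ge5$ also compares a long cycle with a path, and I claim no novelty for that principle. The new ingredients are the two constructions and their analysis.

## 2. Lagrangians

A *weighting* of an $r$-graph $G$ assigns a number $\omega(v)\ge0$ to each vertex. Put
$$P=P_G(\omega)=\sum_{e\in G}\prod_{v\in e}\omega(v).$$
Let $\lambda(G)$ be $r!$ times the maximum of $P$ over weightings of total weight $1$. A single edge has $\lambda=r!/r^r$.

We have $\lambda(G)\in\Pi^{(r)}$. Indeed, forbid all $r$-graphs that are not contained in a blow-up of $G$. The remaining $r$-graphs are the subgraphs of blow-ups of $G$. Those on $N$ vertices have at most $\lambda(G)N^r/r!$ edges, and this is asymptotically attained. (Pikhurko [11] showed that $\lambda(G)$ is even the Turán density of a finite family.)

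The next two lemmas are standard.

**Lemma 3.** *Suppose that $\omega$ maximizes $P$ among weightings of total weight $r$, and that $P>0$. Then $\partial_vP=P$ whenever $\omega(v)>0$. For every vertex set $S$,*
$$\sum_{v\in S}\omega(v)=\frac1P\sum_{e\in G}|e\cap S|\prod_{v\in e}\omega(v).\tag{1}$$
*In particular, every weight is at most $1$.*

*Proof.* The partial derivatives at vertices of positive weight are equal, since otherwise moving weight between two such vertices would increase $P$. Euler's identity $\sum_v\omega(v)\partial_vP=rP$ shows that their common value is $P$. Summing $\omega(v)\partial_vP=\omega(v)P$ over $v\in S$ gives (1). ∎

**Lemma 4.** *Suppose that for every $n\ge2$ there is an $r$-graph $G_n$ with pairwise disjoint $n$-element vertex sets $U_1,\dots,U_k$ such that*

1. *$\lambda(G_n)>\alpha$;*
2. *deleting any one vertex from each $U_i$ leaves an $r$-graph with $\lambda\le\alpha$.*

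*Then $\lambda(G_n)\to\alpha$, and $\alpha$ is a non-jump.*

*Proof.* Take an optimal weighting of $G_n$ of total weight $r$. Let $S$ consist of a lightest vertex from each $U_i$, so that $S$ has weight at most $r/n$. By (1), the edges meeting $S$ contribute at most $(r/n)P$. Hence
$$(1-r/n)\lambda(G_n)\le\lambda(G_n-S)\le\alpha<\lambda(G_n).$$
So the Turán densities $\lambda(G_n)$ tend to $\alpha$ from above. ∎

From now on, **a vertex and its weight are denoted by the same symbol**.

## 3. Proof of Theorem 1

### 3.1 The construction

Fix $n\ge2$. The 4-graph $G_n$ has five vertices $x,y,s,t,h$, together with the vertex sets
$$\mathcal A=\{a_i:i\in\mathbb Z_n\},\qquad \mathcal B=\{b_i:i\in\mathbb Z_n\}\cup\{b_*\}.$$
Each $v\in\mathcal A\cup\mathcal B$ has a *successor* $v^+$, given by
$$a_i^+=b_i,\qquad b_i^+=a_{i+1},\qquad b_*^+=a_0 .$$
There are three types of edges:

1. $\{x,b,u,v\}$, where $b\in\mathcal B$, $u\in(\mathcal A\setminus\{b^+\})\cup\{s,t\}$ and $v\in\{b^+,h\}$;
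2. $\{y,a,u,v\}$, where $a\in\mathcal A$, $u\in(\mathcal B\setminus\{a^+\})\cup\{s\}$, $v\in\{a^+,t,h\}$ and $(u,v)\ne(s,t)$;
3. the single edge $\{x,y,s,t\}$.

No edge is listed twice, since an edge of type 1 has exactly one vertex in $\mathcal B$ and an edge of type 2 has exactly one vertex in $\mathcal A$. Every edge contains $x$ or $y$. The edge of type 3 is the only edge containing both $x$ and $y$, and the only edge containing both $s$ and $t$.

Given a weighting, let $A$ and $B$ be the total weights of $\mathcal A$ and $\mathcal B$, and put
$$C=s+t+h,\qquad X=A+B+C,\qquad w=st .$$
Then
$$P=xP_1+yP_2+yw(x-A),\tag{2}$$
where
$$P_1=\sum_{b\in\mathcal B}b\,(A-b^++s+t)(b^++h),\qquad P_2=\sum_{a\in\mathcal A}a\,(B-a^++s)(a^++t+h).$$

Define
$$\rho_1=s+t+\frac{A-C}2,\qquad \rho_2=s+\frac{B-C}2,$$
$$L_1=\sum_{b\in\mathcal B}b\,(b^+-\rho_1)^2,\qquad L_2=\sum_{a\in\mathcal A}a\,(a^+-\rho_2)^2 .$$
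Writing each product of two brackets as a difference of squares gives
$$P_1=\tfrac14B(X-B)^2-L_1,\qquad P_2=\tfrac14A(X-A)^2-L_2 .\tag{3}$$
We also use the identity
$$\tfrac14z(X-z)^2=\Big(\frac X3\Big)^3-\frac14\Big(z-\frac X3\Big)^2\Big(\frac{4X}3-z\Big).\tag{4}$$
In particular, $P_1,P_2\le(X/3)^3$.

We work with total weight $4$. The value $P=1$ then corresponds to $\lambda=3/32$.

### 3.2 The whole cycle gains

**Proposition 5.** $\lambda(G_n)>3/32$.

*Proof.* Let $\tau=1/(16n^2)$ and assign the weights
$$x=1-\frac\tau2,\qquad y=\frac\tau2,\qquad a_i=\frac{1-\tau}n,\qquad b_i=\frac1{2n},\qquad b_*=\frac12,$$
$$s=\frac1{2n}+\frac\tau2,\qquad t=\frac1{2n}+\frac\tau2-\frac\tau n,\qquad h=1-\frac{1-\tau}n .$$
Then $A=1-\tau$, $B=1$ and $C=1+\tau$, so the total weight is $4$. Also $\rho_1=(1-\tau)/n$ and $\rho_2=1/(2n)$, so $L_1=L_2=0$.

By (3) and (4), we have $P_1=1$ and $P_2=1-\tau^2(3+\tau)/4\ge1-\tau^2$. Moreover, $w\ge1/(4n^2)=4\tau$ and $x-A=\tau/2$. So (2) gives
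$$P\ge x+y(1-\tau^2)+2y\tau^2=1+y\tau^2>1 .\qquad∎$$

### 3.3 A broken cycle does not gain

**Proposition 6.** *For every $j\in\mathbb Z_n$, we have $\lambda(G_n-a_j)\le3/32$.*

*Proof.* Take an optimal weighting of $G_n-a_j$ of total weight $4$, and set $a_j=0$. Suppose for a contradiction that $P>1$.

**Step 1: the edge of type 3 is light.** Put $g=xyw/P$. If $g=0$, then (2) and the AM–GM inequality give $P\le(x+y)(X/3)^3\le1$. So $g>0$, and $x,y,s,t$ are all positive. Also $g<1$, because $xyst\le1<P$.

Lemma 3 gives
$$x\le1,\qquad t\le1,\qquad x+y=1+g,\qquad s+t\le1+g .\tag{5}$$
In particular $X=3-g$, and $g<xyst\le(1+g)^4/16$. Since
$$(1+g)^4-16g=(1-g)(1-11g-5g^2-g^3),$$
it follows that
$$g<\frac1{11},\qquad w\le\frac{(1+g)^2}4<\frac3{10}.\tag{6}$$

Put $\eta=1-x$, so that $y=\eta+g$. Then $g/x<yw\le w(\eta+g/x)$. Hence $\eta>0$ and, by (6),
$$g\le\frac gx\le\frac{10}7w\eta\le\frac37\eta .\tag{7}$$

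**Step 2: the degree conditions at $y$ and $x$.** Put $\tau=1-A$. By Lemma 3,
$$P_2+w(\tau-\eta)=\partial_yP=P>1 .$$
Since $A\le X\le3$, equation (3) gives
$$P_2\le\tfrac14A(3-A)^2-L_2=1-\tfrac14\tau^2(3+\tau)-L_2\le 1 .$$
Therefore $\tau>\eta>0$ and
$$\tfrac34\tau^2+L_2<w(\tau-\eta).\tag{8}$$
Our goal is to contradict (8). It implies $\frac34\tau^2<w\tau$ and $w\eta<w\tau-\frac34\tau^2\le w^2/3$. Together with (7), this gives
$$\tau<\frac{4w}3,\qquad\eta<\frac w3,\qquad g<\frac w7 .\tag{9}$$

Next, $P_1+yw=\partial_xP=P$, so $P_1=P(1-g/x)\ge1-g/x$. Put $\beta=B-X/3$. By (3), (4) and (7),
$$\begin{aligned}
\tfrac14\beta^2(X-\beta)+L_1&=\Big(1-\frac g3\Big)^3-P_1\le\frac gx-g+\frac{g^2}3\\
&\le\frac gx\Big(\eta+\frac g3\Big)\le\frac{80}{49}w\eta^2\le\frac53w\eta^2 .
\end{aligned}$$
Let $\gamma=\max(-\beta,0)$. Since $X-\beta\ge0$ and $X/4\ge2/3$, we obtain
$$\tfrac23\gamma^2+L_1\le\tfrac53w\eta^2 .\tag{10}$$
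In particular $\gamma^2\le\frac34\eta^2$, so $\gamma\le\eta<w/3<1/10$. Hence $B\ge1-g/3-\gamma>1/2$.

Substituting $C=X-A-B$ into the definitions of $\rho_1$ and $\rho_2$, and using (9), gives
$$\rho_1=s+t-\tau+\frac g3+\frac\beta2\ge s+t-\frac{3w}2,\tag{11}$$
$$\rho_2=s-\frac\tau2+\frac g6+\beta\ge s-\frac\tau2-\gamma .\tag{12}$$

**Step 3: locating the break.** Let $\mu=\rho_1-w$. By (11) and (6),
$$\mu\ge s+t-\tfrac52w\ge2\sqrt w-\tfrac52w>0 .\tag{13}$$
If $a_i\le\mu$ for every $i$, then $L_1\ge Bw^2>w^2/2$. But (9) and (10) give $L_1\le\frac5{27}w^3<w^2/2$. So some $a_i$ exceeds $\mu$. Since $a_j=0<\mu$, there is an index $k\in\mathbb Z_n$ with
$$a_k>\mu\ge a_{k+1}.$$

As $b_k^+=a_{k+1}$, we have $L_1\ge b_kw^2$. Insert this into (10) and divide by $w\eta$. Using $w/\eta\ge3$ and $2/(3w)\ge2$, we get
$$3b_k+\frac{2\gamma^2}\eta\le\frac53\eta .$$
Consequently
$$b_k+\gamma\le\frac59\eta+\Big(\gamma-\frac{2\gamma^2}{3\eta}\Big)\le\Big(\frac59+\frac38\Big)\eta<\eta .$$

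Put $R=\rho_2-b_k$. By (12), $R\ge s-\tau/2-\eta$. Since $a_k^+=b_k$, we conclude that
$$0<s+(\tau-\eta)\le R+\tfrac32\tau,\qquad L_2\ge a_kR^2 .\tag{14}$$

**Step 4: the loss at the break exceeds the gain.** We claim that
$$a_k\ge\frac t{4-3t}.\tag{15}$$
By (5) and (9), $1-t\ge s-g\ge s-st/7\ge6s/7$. Together with (13), this gives
$$\begin{aligned}
a_k-\frac t{4-3t}&\ge s-\frac52st+\frac{3t(1-t)}{4-3t}\\
&\ge s\Big(1-\frac52t+\frac{18t}{7(4-3t)}\Big)=s\cdot\frac{105t^2-146t+56}{14(4-3t)} .
\end{aligned}$$
The last expression is positive, because $146^2=21316<23520=4\cdot105\cdot56$. This proves (15), which is equivalent to $\frac t4\big(\frac1{a_k}+3\big)\le1$.

Now apply the AM–GM inequality, (14) and the Cauchy–Schwarz inequality:
$$\begin{aligned}
w(\tau-\eta)=t\cdot s(\tau-\eta)&\le\frac t4\Big(R+\frac32\tau\Big)^2\\
&\le\frac t4\Big(\frac1{a_k}+3\Big)\Big(a_kR^2+\frac34\tau^2\Big)\le L_2+\frac34\tau^2 .
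\end{aligned}$$
This contradicts (8). ∎

Theorem 1 follows from Propositions 5 and 6 and Lemma 4, applied with the single set $U_1=\mathcal A$. Optimal blow-ups of $G_n$, for a large fixed $n$, give the statement in Erdős's formulation. ∎

## 4. Proof of Theorem 2

### 4.1 The construction

Fix $n\ge2$. The 3-graph $H_n$ has a vertex $h$ and four further classes $\mathcal A,\mathcal B,\mathcal C,\mathcal D$, each of size $n$. The notation of this section is independent of Section 3.

Take two directed cycles of length $2n$. The first alternates between $\mathcal A$ and $\mathcal B$, and the second alternates between $\mathcal C$ and $\mathcal D$. Write $v^+$ for the successor of $v$ on its cycle, and call the pairs $\{v,v^+\}$ *special*. Define
$$N(v)=\begin{cases}\mathcal B\cup\mathcal C&\text{if }v\in\mathcal A,\\ \mathcal A\cup\mathcal D&\text{if }v\in\mathcal B,\\ \mathcal B\cup\mathcal D&\text{if }v\in\mathcal C,\\ \mathcal A\cup\mathcal C&\text{if }v\in\mathcal D.\end{cases}$$
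Thus $N(v)$ contains $v^+$ and is disjoint from the class of $v$. There are two types of edges:

1. $\{h,u,v\}$, where $u$ and $v$ lie in different classes and $\{u,v\}$ is not special;
2. $\{v,v^+,u\}$, where $v\ne h$ and $u\in N(v)\setminus\{v^+\}$.

No edge is listed twice. A triple containing two special pairs has the form $\{v,v^+,v^{++}\}$, and it is not listed for $v$ because $v^{++}\notin N(v)$.

### 4.2 An exact formula

Given a weighting, let $A,B,C,D$ be the weights of the four classes and let $T$ be the total weight. Put
$$m=\frac{A+B+C+D}4,\qquad d=\frac{A+B-C-D}4,$$
$$p=\frac{B+C-A-D}4,\qquad q=\frac{B+D-A-C}4,$$
$$\theta=m-\frac h2,\qquad M_1=A+B,\qquad M_2=C+D .$$
For $v\ne h$, define $\theta_v$ so that $N(v)$ has weight $h+2\theta_v$. On $\mathcal A,\mathcal B,\mathcal C,\mathcal D$ its values are $\theta+p$, $\theta-p$, $\theta+q$, $\theta-q$ respectively. Let
$$L_1=\sum_{v\in\mathcal A\cup\mathcal B}v\,(v^+-\theta_v)^2,\qquad L_2=\sum_{v\in\mathcal C\cup\mathcal D}v\,(v^+-\theta_v)^2 .$$

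**Lemma 7.** *Every weighting of $H_n$ satisfies*
$$P=\frac{T^3}{18}+\frac49\theta^3-2hd^2-M_2p^2-M_1q^2-L_1-L_2 .\tag{16}$$

*Proof.* Let $e_2$ be the sum of the six pairwise products of $A,B,C,D$, so that $e_2=6m^2-2(p^2+q^2+d^2)$. Summing over the two types of edges gives
$$P=h\Big(e_2-\sum_{v\ne h}vv^+\Big)+\sum_{v\ne h}vv^+(h+2\theta_v-v^+)=he_2+\sum_{v\ne h}v\theta_v^2-L_1-L_2 .$$
We have
$$B-A=2(p+q),\qquad C-D=2(p-q).\tag{17}$$
Therefore
$$\begin{aligned}
\sum_{v\ne h}v\theta_v^2&=M_1(\theta^2+p^2)+2\theta p(A-B)+M_2(\theta^2+q^2)+2\theta q(C-D)\\
&=4m\theta^2+(M_1-4\theta)p^2+(M_2-4\theta)q^2 .
\end{aligned}$$
Since $2h+4\theta=4m=M_1+M_2$, it follows that
$$P=6hm^2+4m\theta^2-2hd^2-M_2p^2-M_1q^2-L_1-L_2 .$$
Finally, $h=2m-2\theta$ and $T=6m-2\theta$, so
$$6hm^2+4m\theta^2=12m^3-12m^2\theta+4m\theta^2=\frac{T^3}{18}+\frac49\theta^3.\qquad∎$$

Give $h$ weight $2n-2$ and every other vertex weight $1$. Then $\theta=1$, $T=6n-2$ and $p=q=d=L_1=L_2=0$. By (16),
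$$\lambda(H_n)\ge\frac{6P}{T^3}=\frac13\Big(1+\frac1{(3n-1)^3}\Big)>\frac13 .\tag{18}$$

### 4.3 The loss along a path

**Lemma 8.** *Let $\alpha\ge\beta>0$, and let $c_1,\dots,c_\ell$ alternate between $\alpha$ and $\beta$, starting with either. Let $z_1,\dots,z_\ell\ge0$ have sum $M$, and put $z_{\ell+1}=0$. Then*
$$\sum_{i=1}^\ell z_i(z_{i+1}-c_i)^2\ge\tfrac12\beta^2\min(M,\alpha).$$

*Proof.* Let $Z=\beta^2\min(M,\alpha)$. Then $Z\le\sum_iz_ic_i^2$. So we can choose an index $j$ and numbers $z_i'$ with $\sum_iz'_ic_i^2=Z$, where
$$z'_i=0\ \ (i<j),\qquad0\le z'_j\le z_j,\qquad z'_i=z_i\ \ (i>j).$$
Then
$$\sum_iz_i(z_{i+1}-c_i)^2\ge\sum_iz'_i(z'_{i+1}-c_i)^2\ge Z-2\alpha\sum_iz'_iz'_{i+1}.$$
Let $U$ and $W$ be the sums of the $z_i'$ over the two parity classes of indices, named so that $\alpha^2U+\beta^2W=Z$. Then
$$\sum_iz'_iz'_{i+1}\le UW\le\frac{Z^2}{4\alpha^2\beta^2}.$$
Since $Z\le\alpha\beta^2$, the original sum is at least $Z-Z^2/(2\alpha\beta^2)\ge Z/2$. ∎

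### 4.4 Broken cycles do not gain

**Proposition 9.** *If each of the two cycles contains a vertex of weight $0$, then $P\le T^3/18$.*

*Proof.* If $\theta\le0$, this is immediate from (16). Otherwise rescale the weighting so that $\theta=1$. By (16), it suffices to prove that
$$F:=M_2p^2+M_1q^2+L_1+L_2\ge\frac49 .$$
We have $M_1+M_2=4+2h\ge4$. By (17),
$$\big||p|-|q|\big|\le\tfrac12\min(M_1,M_2).$$
The rest of the argument is symmetric under exchanging $(M_1,p,L_1)$ with $(M_2,q,L_2)$. So assume $M_1\ge M_2$, which gives $M_1\ge2$.

Open each cycle at a vertex of weight $0$. If $|p|<1$, apply Lemma 8 to the first path with $\alpha=1+|p|\le M_1$ and $\beta=1-|p|$. This gives $L_1\ge\frac12(1-|p|)^2(1+|p|)$. Since $(1-z)^2(1+z)=1-\frac54z+z(z-\frac12)^2$, we obtain
$$L_1\ge\tfrac12-\tfrac58|p| .\tag{19}$$
Similarly, if $|q|<1$, then Lemma 8 gives $L_2\ge\frac12(1-|q|)^2\min(M_2,1)$, and so
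$$L_2\ge\big(\tfrac12-|q|\big)\min(M_2,1).\tag{20}$$
Inequality (19) holds trivially when $|p|\ge1$, and (20) holds trivially when $|q|\ge1$.

*Case 1: $M_2\ge1$.* Here
$$F\ge\Big(p^2-\frac58|p|+\frac12\Big)+\Big(2q^2-|q|+\frac12\Big)\ge\frac{103}{256}+\frac38>\frac49 .$$

*Case 2: $M_2\le1$.* Discard the term $M_2p^2$, and use $M_1\ge4-M_2$ and $|p|\le|q|+M_2/2$. This gives
$$F\ge\frac12+\frac3{16}M_2-\Big(\frac58+M_2\Big)|q|+(4-M_2)q^2 .$$
For fixed $q$, the right side is an affine function of $M_2$, so it suffices to check $M_2=0$ and $M_2=1$. The two values are
$$\frac12-\frac58|q|+4q^2\ge\frac{487}{1024}\qquad\text{and}\qquad\frac{11}{16}-\frac{13}8|q|+3q^2\ge\frac{359}{768}.$$
Both bounds exceed $4/9$. ∎

By Proposition 9, deleting any vertex of $\mathcal A$ and any vertex of $\mathcal C$ from $H_n$ leaves a 3-graph with $\lambda\le3!/18=1/3$. Theorem 2 now follows from (18) and Lemma 4, applied with $U_1=\mathcal A$ and $U_2=\mathcal C$. ∎

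## 5. What remains

The smallest non-jump for $r$-graphs equals $r!/r^r$ for every $r\ge4$. For $r=3$ it lies in $[2/9,\,1/3]$. Baber and Talbot [1] showed that all numbers in $[0.2299,0.2316)$ and $[0.2871,8/27)$ are jumps for 3-graphs. Whether $2/9$ is a jump remains open.
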